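# Agnostic learning of halfspaces with queries in polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that halfspaces can be learned with membership queries to error opt + ε in time poly(n, 1/ε), for arbitrary labels and under any product distribution. This answers a 2008 question of Gopalan, Kalai and Klivans about the uniform distribution. It also removes the exponential dependence on 1/ε from the best known Gaussian algorithm. The same method learns intersections of polynomially many halfspaces, and depth-two majority circuits, in polynomial time.

The algorithm builds tensor trains in left-orthonormal form and samples from their exact leverage scores, a technique introduced by Bharadwaj, Rakhshan, Malik and Rabusseau to accelerate tensor decomposition. We use it to prove an algorithmic regularity lemma for all prefix cuts of the variables at once.

## 1. Introduction

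### 1.1 Model

Let $\mu=\mu_1\times\dots\times\mu_n$ be an unknown product distribution on $\mathbb R^n$. The learner may draw points from $\mu$ and may query any point $x$. A query returns a label $Y\in[-1,1]$ whose distribution depends only on $x$, independently across queries. Put $f(x)=\mathbb E[Y\mid x]$. We assume nothing about $f$ except measurability. Deterministic labels are a special case.

Write $\langle g,h\rangle=\mathbb E_\mu[gh]$ and $\|g\|^2=\langle g,g\rangle$, and set $\operatorname{sgn}(0)=1$. A halfspace is a function $\operatorname{sgn}(w\cdot x-\theta)$. In classification, $Y\in\{\pm1\}$ and
$$\operatorname{err}(h)=\Pr[h(x)\ne Y]=\tfrac12(1-\langle f,h\rangle).$$
For a class $\mathcal C$, let $\mathrm{opt}=\inf_{h\in\mathcal C}\operatorname{err}(h)$. To *agnostically learn* $\mathcal C$ is to output a hypothesis with error at most $\mathrm{opt}+\varepsilon$. The hypothesis need not lie in $\mathcal C$. Our hypotheses are deterministic, efficiently evaluable, and make no queries.

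All algorithms succeed with probability $1-\delta$. Factors $\operatorname{poly}\log(1/\delta)$ are omitted in this section. Real coordinates are only copied and compared, and labels have finite precision. On $\{\pm1\}^n$ our algorithms are ordinary randomized Turing machines.

### 1.2 Previous results

Gopalan, Kalai and Klivans [GKK08b] asked whether halfspaces are agnostically learnable with queries under the uniform distribution on $\{\pm1\}^n$. Their definition requires time polynomial in both $n$ and $1/\varepsilon$. The following are the best bounds we know for this and the related problems.

**One halfspace.** Polynomial regression takes time $n^{\operatorname{poly}(1/\varepsilon)}$ under the uniform, Gaussian and general product distributions [KKMS08, BOW10]. Without queries, there is strong evidence that this is necessary in the Gaussian case [DKPZ21, DKR23].

Diakonikolas, Kane, Kontonis, Tzamos and Zarifis [DKK+24] showed that queries help. They obtained time $\operatorname{poly}(n)\,2^{\operatorname{poly}(1/\varepsilon)}$ for halfspaces and ReLUs under the Gaussian. They also showed that fully polynomial *proper* learning would refute the small-set expansion hypothesis, and left a lower bound for improper learning as an open problem.

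**Several halfspaces.** Gopalan, Klivans and Meka [GKM12] learn any function of $k$ halfspaces from noiseless queries, under product distributions on the cube, in time $O((nk/\varepsilon)^{k+1})$. Intersections of $k$ halfspaces can be learned, even agnostically, in time $n^{\operatorname{poly}(1/\varepsilon)\log k}$ on the uniform cube [Kan14]. Under the Gaussian, queries give time $\operatorname{poly}(n)\,2^{\operatorname{poly}(\log(k)/\varepsilon)}$ [DKK+24]. In the harder distribution-free model without queries, Alman, Patel and Servedio [APS26] obtain time $2^{\sqrt n(\log n)^{O(k)}}$.

**Circuits and automata.** Jackson [Jac97] learns DNF formulas and majorities of parities in polynomial time, with queries, under the uniform distribution. Karchmer [Kar24] learns majorities of halfspaces on average over certain distributions of targets. Automata are learnable without noise [Ang87], and decision trees are agnostically learnable under the uniform distribution [GKK08a].

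### 1.3 New results

Each theorem holds for every product distribution, with queries.

**Theorem 1.** Halfspaces are agnostically learnable in time $\operatorname{poly}(n,1/\varepsilon)$. On $\{\pm1\}^n$, $\tilde O(n^9/\varepsilon^8)$ queries suffice.

A *linear decision tree* has an open or closed halfspace test at each internal node.

**Theorem 2.** Boolean linear decision trees of depth $k$, and hence arbitrary functions of $k$ halfspaces, are agnostically learnable in time $\operatorname{poly}(n,2^k,1/\varepsilon)$.

This improves the $n^{\Theta(k)}$ dependence of [GKM12] even without noise. Exponential dependence on $k\le n$ is necessary, since the class contains all functions of $k$ bits.

**Theorem 3.** Let $\mathcal C$ be the class of depth-two circuits $\operatorname{sgn}(a_0+\sum_{i\ge1}a_ih_i)$, where the $h_i$ are arbitrary halfspaces and the $a_i$ are integers with $\sum_{i\ge0}|a_i|\le W$. In time $\operatorname{poly}(n,W,1/\varepsilon)$ one can achieve error at most $(4W+3)\,\mathrm{opt}+\varepsilon$.

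In particular, with noiseless labels, intersections of $k$ halfspaces and depth-two majority circuits of size $k$ are learnable in time $\operatorname{poly}(n,k,1/\varepsilon)$. This extends Jackson's theorem from unions of subcubes to unions of halfspaces.

**Theorem 4.** Let labels lie in $[-1,1]$ and let $W\ge1$. In time $\operatorname{poly}(n,W,1/\varepsilon)$ one can find $p$ such that
$$\mathbb E(Y-p)^2\le\mathbb E(Y-h)^2+\varepsilon$$
for every finite sum $h(x)=\sum_i\sigma_i(w_i\cdot x)$ with monotone $\sigma_i:\mathbb R\to\mathbb R$ and $\sum_i\|\sigma_i(w_i\cdot x)\|\le W$.

This covers ReLUs and one-hidden-layer networks with unknown monotone activations.

**Theorem 5.** Let $\Sigma$ be a finite alphabet. Let $\mathcal C$ consist of all $h:\Sigma^n\to\{\pm1\}$ that, for each split $(x_{\le j},x_{>j})$, have a public-coin two-party protocol with $B$ bits and error at most $\varepsilon^2/(64n)$. Then $\mathcal C$ is agnostically learnable in time $\operatorname{poly}(n,|\Sigma|,2^B,1/\varepsilon)$.

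In particular, time $\operatorname{poly}(n,|\Sigma|,w,1/\varepsilon)$ suffices for $w$-state deterministic automata on strings of length $n$. The same holds for width-$w$ read-once branching programs with a known variable order.

### 1.4 Method and credit

Bharadwaj, Rakhshan, Malik and Rabusseau [BRMR24] keep a tensor train in orthonormal form. Its exponentially tall prefix matrix then has the identity as its Gram matrix, and its leverage scores can be sampled exactly. Each new core can therefore be computed from few entries of the tensor. We apply this idea to the table of labels.

We replace their alternating least squares step by a spectral truncation, as in TT-SVD [Ose11]. What is discarded at cut $j$ may have large $L^2$ norm, but it has small operator norm across that cut. A halfspace is close to a short sum of rectangles across every cut, so it barely correlates with any discarded piece.

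Several other ingredients have precedents.

- A spectral sweep underlies the agnostic learner for matrix product states of Bakshi et al. [BBK+24], developed further in [AD26, CC26]. Those algorithms use copies of a quantum state.
- Queries in pairs with a common suffix come from the Goldreich–Levin and Kushilevitz–Mansour algorithms [GL89, KM93].
- Our outer loop is the standard potential argument from weak regularity and agnostic boosting [FK99, TTV09, KK09, Fel10].
- Nisan [Nis93] used the low communication complexity of threshold gates to prove lower bounds.

Our contribution is the classical query algorithm of Theorem 8 and its use to derive Theorems 1–5.

## 2. Orthonormal chains and leverage sampling

In Sections 2–5 the domain is a finite product $\Omega=\Omega_1\times\dots\times\Omega_n$ with $|\Omega_i|\le q$. The probabilities $\mu_i(\omega)$ are known, and each is the square of a positive rational. Running times are also polynomial in their bit length. Section 6 removes these assumptions. We write $|\cdot|$ for the Euclidean norm.

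An *orthonormal chain* of length $j$ is a row-vector-valued function
$$u(x_1,\dots,x_j)=A_1(x_1)\cdots A_j(x_j).$$
Its cores $A_i(\omega)\in\mathbb R^{r_{i-1}\times r_i}$, with $r_0=1$, satisfy
$$\sum_{\omega\in\Omega_i}\mu_i(\omega)A_i(\omega)^\top A_i(\omega)=I.\tag{1}$$

Parts (a) and (b) of the next lemma are a weighted form of the construction in [BRMR24].

**Lemma 6.** Let $u$ be an orthonormal chain with $r=r_j$, and write $\mu$ for $\mu_{\le j}$.

(a) $\mathbb E_\mu[u^\top u]=I$.

(b) The leverage distribution $\pi(x)=\mu(x)|u(x)|^2/r$ can be sampled in time polynomial in the size of the cores.

(c) Let $\nu=(\mu+\pi)/2$ and $\psi(x)=u(x)\mu(x)/\nu(x)$. Then $\mathbb E_\nu[g\psi]=\mathbb E_\mu[gu]$ for every $g$, and
$$|\psi(x)|\le\sqrt r,\qquad \mathbb E_\nu[\psi^\top\psi]\preceq2I.$$

*Proof.* (a) Average over $x_1,x_2,\dots$ in turn and use (1).

(b) Choose $s\in[r]$ uniformly, and let $v_j$ be the $s$-th standard column vector. For $i=j,\dots,1$, draw $x_i=\omega$ with probability
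$$\mu_i(\omega)\,|A_i(\omega)v_i|^2/|v_i|^2,$$
and set $v_{i-1}=A_i(x_i)v_i$. By (1), these probabilities sum to one. Their product telescopes to $\mu(x)|v_0|^2$, and $v_0$ is the $s$-th coordinate of $u(x)$. Averaging over $s$ gives $\pi$.

(c) The identity is immediate. Since $\psi=2u/(1+|u|^2/r)$, the AM–GM inequality gives $|\psi|\le\sqrt r$. Finally, $\mathbb E_\nu[\psi^\top\psi]=\mathbb E_\mu[(\mu/\nu)u^\top u]\preceq2I$. ∎

## 3. One sweep

At cut $j\in[n]$, write a point as $(x,y)\in\Omega_{\le j}\times\Omega_{>j}$. For $j=n$ the second factor is a single point. The operator norm of $R:\Omega\to\mathbb R$ across cut $j$ is
$$\|R\|_{(j)}=\sup\big\{\mathbb E[R(x,y)a(x)b(y)]:\ \|a\|,\|b\|\le1\big\}.$$

**Lemma 7.** Suppose queries return labels in $[-1,1]$ with mean $F$, and let $\tau,\delta\in(0,1/2)$. There is an algorithm that makes $O(nq\tau^{-6}\log\frac{nq}{\tau\delta})$ queries, runs in time $\operatorname{poly}(n,q,1/\tau,\log\frac1\delta)$, and with probability $1-\delta$ does one of the following.

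1. It returns a scalar orthonormal chain $u$ of length $n$ with $|\langle F,u\rangle|>\tau/2$.
2. It reports "regular", and $F=R_1+\dots+R_n$ for pairwise orthogonal functions $R_j$ with $\|R_j\|_{(j)}\le\tau$.

*Proof.* Start with $u_0=1$. At step $j$ we hold an orthonormal chain $u_{j-1}$ with $1\le r_{j-1}\le4/\tau^2$.

**Extension.** Let $e_j(\omega)\in\mathbb R^{\Omega_j}$ be the row vector with entry $\mu_j(\omega)^{-1/2}$ at position $\omega$ and zeros elsewhere. The core $E_j(\omega)=I_{r_{j-1}}\otimes e_j(\omega)$ satisfies (1). Hence
$$\phi(x)=u_{j-1}(x_{<j})E_j(x_j)$$
is an orthonormal chain with $d=r_{j-1}|\Omega_j|\le4q/\tau^2$ coordinates. Define
$$c(y)=\mathbb E_x[F(x,y)\phi(x)],\qquad G=\mathbb E_y[c(y)^\top c(y)].$$
The matrix $G$ is positive semidefinite. Bessel's inequality gives $\operatorname{tr}G\le\|F\|^2\le1$.

**Estimation.** Take $\nu$ and $\psi$ from Lemma 6 for the chain $\phi$. Independently draw $y\sim\mu_{>j}$ and $x,x'\sim\nu$. Query $(x,y)$ and $(x',y)$ to obtain labels $Y,Y'$, and set
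$$Z=YY'\,\psi(x)^\top\psi(x').$$
Given $y$, the vectors $Y\psi(x)$ and $Y'\psi(x')$ are independent with mean $c(y)$. Thus $\mathbb EZ=G$. Lemma 6(c) also gives
$$\|Z-G\|_{\rm op}\le2d,\qquad \mathbb E[ZZ^\top]\preceq2dI,\qquad \mathbb E[Z^\top Z]\preceq2dI.$$

The matrix Bernstein inequality [Tro12, Theorem 1.6] states the following. If $N$ independent centered $d\times d$ matrices have norm at most $b$, and both second-moment matrices of each are $\preceq vI$, then their average has norm at least $t$ with probability at most $2d\exp\big(-\frac{Nt^2/2}{v+bt/3}\big)$.

Apply this with $b=v=2d$ and $t=\tau^2/16$. An average of $O(d\tau^{-4}\log(nd/\delta))$ copies of $Z$ is within $\tau^2/16$ of $G$, except with probability $\delta/n$. Symmetrize the average and round its entries to $O(\log(d/\tau))$ bits. This gives a symmetric $M$ with $\|M-G\|_{\rm op}\le\tau^2/8$.

Next compute an exactly orthogonal rational matrix $U$ and a diagonal matrix $D$ with $\|U^\top MU-D\|_{\rm op}\le\tau^2/8$ (see the Appendix). Then
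$$\|U^\top GU-D\|_{\rm op}\le\tau^2/4.\tag{2}$$

**Truncation.** Let $K$ consist of the columns of $U$ whose entry in $D$ exceeds $\tau^2/2$. Let $L$ consist of the remaining columns. By (2),
$$o^\top Go>\tau^2/4\ \text{ for each column $o$ of $K$},\qquad L^\top GL\preceq\tau^2I.\tag{3}$$
Since $\operatorname{tr}G\le1$, the number $r_j$ of columns of $K$ is at most $4/\tau^2$.

If $r_j=0$, stop and report "regular". Otherwise put $u_j=\phi K$. Its last core $E_j(\omega)K$ satisfies (1), so the invariant is maintained. If step $n$ ends with $r_n\ge1$, return $u=\phi o$ for a column $o$ of $K$.

**Correctness of outcome 1.** At $j=n$ we have $\langle F,\phi o\rangle^2=o^\top Go>\tau^2/4$.

**Correctness of outcome 2.** Suppose the algorithm stops at step $m$. For $j\le m$, let $V_j$ be the span of the coordinates of $u_j$, tensored with $L^2(\mu_{>j})$. Thus $V_0=L^2(\mu)$ and $V_m=\{0\}$.

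The coordinates of $e_j$ span $L^2(\mu_j)$. So $V_{j-1}$ is the span of the coordinates of the step-$j$ chain $\phi$, tensored with $L^2(\mu_{>j})$. In particular $V_j\subseteq V_{j-1}$.

Let $P_j$ be the orthogonal projection onto $V_j$. Put $R_j=(P_{j-1}-P_j)F$ for $j\le m$, and $R_j=0$ for $j>m$. These functions are pairwise orthogonal and sum to $F$. In the notation of step $j$, we have $P_{j-1}F=\phi c^\top$ and $P_jF=\phi KK^\top c^\top$. Therefore
$$R_j(x,y)=\phi(x)LL^\top c(y)^\top.$$
Let $\|a\|,\|b\|\le1$ and put $\lambda=\mathbb E[a\phi]L$. Bessel's inequality gives $|\lambda|\le1$. By Cauchy–Schwarz and (3),
$$\mathbb E[R_j\,ab]=\mathbb E_y\big[b(y)\,\lambda L^\top c(y)^\top\big]\le(\lambda L^\top GL\lambda^\top)^{1/2}\le\tau.$$

A union bound over the $n$ steps completes the proof. ∎

## 4. A regularity lemma for all prefix cuts

**Theorem 8.** Let $\tau,\delta\in(0,1/2)$ with $\tau$ rational. Using $O(nq\tau^{-8}\log\frac{nq}{\tau\delta})$ queries and polynomial time, one can find $p:\Omega\to[-1,1]$ such that, with probability $1-\delta$:

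(i) $f-p=R_1+\dots+R_n$, where $\sum_j\|R_j\|^2\le1$ and $\|R_j\|_{(j)}\le2\tau$;

(ii) $|\langle f-p,p\rangle|\le3\tau$ and $|\langle f-p,\operatorname{sgn}p\rangle|\le3\tau$.

*Proof.* Start with $p=0$ and repeat the following steps.

1. Estimate $\langle f-p,v\rangle$ to within $\tau$ for $v=p$ and for $v=\operatorname{sgn}p$. If an estimate exceeds $2\tau$ in absolute value, select that $v$ and go to step 3.
2. Run Lemma 7 on $F=(f-p)/2$, using the labels $(Y-p(x))/2$. If it reports "regular", output $p$. Otherwise let $v$ be the returned chain, and estimate $\langle f-p,v\rangle$ to within $\tau$.
3. Let $s$ be the sign of the estimate for $v$. Replace $p$ by $\operatorname{clip}(p+s\tau v)$, where clip is pointwise projection onto $[-1,1]$.

Each scalar estimate is an average of variables in $[-2,2]$, so Hoeffding's inequality applies. In step 2 these variables are $(Y-p(x))\psi(x)$ with $x\sim\nu$, from Lemma 6(c) with $r=1$. Give each estimate and each sweep failure probability $\delta\tau^2/8$, and suppose all succeed.

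Whenever we reach step 3, we have $\|v\|\le1$ and $s\langle f-p,v\rangle>\tau$. Since $f$ takes values in $[-1,1]$, clipping cannot increase the distance to $f$. Hence
$$\|f-p_{\rm new}\|^2\le\|f-p\|^2-2\tau s\langle f-p,v\rangle+\tau^2<\|f-p\|^2-\tau^2.$$
Initially $\|f-p\|^2\le1$. So there are at most $\tau^{-2}$ updates, which gives the stated query count and failure probability.

At termination, step 1 gives (ii). For (i), double the decomposition from Lemma 7. Orthogonality gives $\sum_j\|R_j\|^2=\|f-p\|^2\le1$.

The function $p$ is stored as its list of updates. To evaluate $p(x)$, replay the list once while keeping the current value at $x$. This requires no queries. ∎

Call $h$ **$(\Lambda,\eta)$-separable** if for each cut $j$ there is a function $h_j(x,y)=\sum_sa_s(x)b_s(y)$ with
$$\sum_s\|a_s\|\,\|b_s\|\le\Lambda,\qquad\|h-h_j\|\le\eta.$$
The approximations at different cuts may be unrelated.

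**Corollary 9.** The function $p$ of Theorem 8 satisfies, simultaneously for all $(\Lambda,\eta)$-separable $h$,
$$|\langle f-p,h\rangle|\le2n\tau\Lambda+\sqrt n\,\eta.$$

*Proof.* For each $j$,
$$|\langle R_j,h\rangle|\le|\langle R_j,h_j\rangle|+|\langle R_j,h-h_j\rangle|\le2\tau\Lambda+\eta\|R_j\|.$$
Sum over $j$ and use $\sum_j\|R_j\|\le\sqrt n$. ∎

## 5. Threshold trees are separable

A *threshold tree* on $\Omega$ is a decision tree with leaf values in $[-1,1]$. Its tests have the form $\sum_ig_i(x_i)\ge\theta$, for arbitrary $g_i:\Omega_i\to\mathbb R$. Since $\Omega$ is finite, this includes strict inequalities.

**Lemma 10.** Let $k\ge1$, $\eta\in(0,1/2]$, $\ell=\lceil\log_2(1/\eta)\rceil$ and $t=3k+5\ell$. Every threshold tree $h$ of depth at most $k$ is $(\Lambda,\eta)$-separable with
$$\Lambda=2^{k/2}\binom tk\le\frac{2\cdot17^k}{\eta}.$$
For $k=1$, this gives $\Lambda=O(\log(1/\eta))$.

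*Proof.* Pad the tree so that every leaf has depth exactly $k$, and fix a cut. We refine a partition of $\Omega$ into rectangles for $t$ rounds. Each rectangle carries a node of the tree that all its points reach. Initially the only rectangle is $\Omega$, carrying the root. A rectangle carrying a leaf is *finished* and is not refined further.

Consider an unfinished rectangle $Q=S\times T$. The test at its node has the form $a(x)\ge b(y)$. Let $m$ be a median of $a(x)$ conditional on $x\in S$. Split $Q$ into four rectangles, dropping any that are empty:

- On $\{a\ge m\}\times\{b\le m\}$ the test is true. On $\{a\le m\}\times\{b>m\}$ it is false. These two pieces are *resolved* and move to the appropriate child.
- The pieces $\{a<m\}\times\{b\le m\}$ and $\{a>m\}\times\{b>m\}$ are *unresolved* and keep their node.

Conditional on $Q$, the variables $x$ and $y$ are still independent. Both $\{a\ge m\}$ and $\{a\le m\}$ have conditional probability at least $1/2$. So the unresolved pieces have total mass at most $\mu(Q)/2$. By Cauchy–Schwarz,
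$$\sum_{Q'\text{ unresolved}}\sqrt{\mu(Q')}\le\sqrt{\mu(Q)},\qquad\sum_{Q'\text{ resolved}}\sqrt{\mu(Q')}\le\sqrt{2\mu(Q)}.\tag{4}$$

After $t$ rounds, let $h_j$ equal $h$ on the finished rectangles and $0$ elsewhere.

**The bound $\Lambda$.** The function $h$ is constant on each finished rectangle $Q=S\times T$, and $\|1_S\|\|1_T\|=\sqrt{\mu(Q)}$. Group the finished rectangles according to the set of $k$ rounds in which they or their ancestors were resolved. There are at most $\binom tk$ groups. Applying (4) round by round shows that $\sum\sqrt{\mu(Q)}\le2^{k/2}$ within each group.

**The bound $\eta$.** For a random point, let $N_s$ be the depth of its node after $s$ rounds. In each unfinished rectangle the depth increases with conditional probability at least $1/2$. So $\mathbb E[2^{-N_s}1\{N_s<k\}]$ is multiplied by at most $3/4$ in each round. Since $(3/4)^3<1/2$ and $(3/4)^5<1/4$,
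$$\|h-h_j\|^2\le\Pr[N_t<k]\le2^k(3/4)^t\le4^{-\ell}\le\eta^2.$$

Finally, the binomial theorem gives $\binom tk\le8^k(9/8)^t$. We have $8\sqrt2\,(9/8)^3<17$ and $(9/8)^5<2$. Hence $\Lambda\le17^k2^\ell\le2\cdot17^k/\eta$. ∎

## 6. Unknown product distributions on $\mathbb R^n$

**Proposition 11.** Let $k\ge1$ and $\gamma\in(0,1)$. In the model of Section 1.1, one can find $p:\mathbb R^n\to[-1,1]$ in time $\operatorname{poly}(n,2^k,1/\gamma,\log\frac1\delta)$ such that, with probability $1-\delta$,
$$|\langle f-p,v\rangle|\le\gamma\tag{5}$$
for $v=p$, for $v=\operatorname{sgn}p$, and for every linear decision tree $v$ of depth at most $k$ with leaf values in $[-1,1]$.

*Proof.* Allot failure probability $\delta/3$ to each of Steps 1–3.

**Step 1: cells.** Let $\alpha=\gamma/(16n2^k)$ and draw $m=O(\alpha^{-2}\log(n/\delta))$ points. Partition the $i$-th axis into at most $q=2m+1$ cells. The cells are the sampled values, as singletons, and the open intervals that remain.

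The Dvoretzky–Kiefer–Wolfowitz inequality [Mas90] says that an empirical distribution function from $m$ samples has uniform error greater than $t$ with probability at most $2e^{-2mt^2}$. Each open cell has empirical mass zero. Taking $t=\alpha/2$, we may assume every open cell has true mass at most $\alpha$.

Let $z(x)=(z_1,\dots,z_n)$ be the tuple of cells containing $x$. Its law $\bar\mu$ is a product distribution.

**Step 2: probabilities.** Let $\rho=\gamma/(64nq)$. Using fresh samples, estimate every cell probability to within $\rho$. Let $\Omega_i$ be the set of cells on axis $i$ whose estimate is at least $2\rho$. Kept cells have mass at least $\rho$, and dropped cells have mass at most $3\rho$.

Normalizing the estimates on $\Omega_i$ gives a distribution within total variation distance $3q\rho$ of $\bar\mu_i$. Perturb it by at most $q\rho$ so that each probability is the square of a positive rational (see the Appendix). The resulting product distribution $\hat\mu$ on $\Omega$ satisfies
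$$d_{\rm TV}(\hat\mu,\bar\mu)\le4nq\rho=\gamma/16.$$

**Step 3: simulation.** To answer a query $z\in\Omega$, independently draw each $x_i$ from $\mu_i$ conditioned on the cell $z_i$, and query $x$. Rejection sampling takes at most $1/\rho$ expected draws per coordinate. Because $\mu$ is a product, the label has mean $\bar f(z)=\mathbb E_\mu[f(x)\mid z(x)=z]$.

Set $\eta=\gamma/(4\sqrt n)$ and take $\Lambda$ from Lemma 10. Run Theorem 8 on $(\Omega,\hat\mu,\bar f)$ with $\tau=1/\lceil8n\Lambda/\gamma\rceil$. By Theorem 8(ii) and Corollary 9,
$$|\langle\bar f-p,v\rangle_{\hat\mu}|\le\gamma/2$$
for $v=p$, for $v=\operatorname{sgn}p$, and for every $(\Lambda,\eta)$-separable $v$.

Extend $p$ by zero to tuples outside $\Omega$, and regard it as a function of $x$ through $z(x)$. For any $[-1,1]$-valued function $v$ of the cells,
$$\langle f-p,v\rangle_\mu=\mathbb E_{\bar\mu}[(\bar f-p)v].$$
The integrand lies in $[-2,2]$. Replacing $\bar\mu$ by $\hat\mu$ therefore changes the expectation by at most $\gamma/4$. We conclude that
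$$|\langle f-p,v\rangle_\mu|\le3\gamma/4\tag{6}$$
for $v=p$, for $v=\operatorname{sgn}p$, and for every $[-1,1]$-valued function of the cells whose restriction to $\Omega$ is $(\Lambda,\eta)$-separable.

**Step 4: rounding a tree.** This step is only part of the analysis. Let $h$ be a linear decision tree of depth at most $k$. For each axis $i$ and each cell $\omega$ of positive mass, independently draw a representative $\xi_i(\omega)$ from $\mu_i$ conditioned on $\omega$. Then
$$\tilde h(z)=h(\xi_1(z_1),\dots,\xi_n(z_n))$$
is a threshold tree of depth at most $k$. By Lemma 10, it satisfies (6) for every choice of representatives.

Draw $x\sim\mu$ and replace its coordinates by their representatives one at a time. Consider one halfspace test at the $i$-th replacement, and condition on the current values of the other coordinates. These values are independent of $z_i$. The test is monotone in coordinate $i$, so it is nonconstant on at most one cell. That cell is not a singleton and so has mass at most $\alpha$. Thus this replacement changes the test with probability at most $\alpha$.

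The tree has fewer than $2^k$ tests. So for some choice of representatives, $\Pr[h(x)\ne\tilde h(z(x))]\le2^kn\alpha=\gamma/16$. For this choice, $|\langle f-p,h-\tilde h\rangle|\le\gamma/4$. Together with (6), this proves (5). ∎

## 7. Proofs of the main theorems

**Proof of Theorems 1 and 2.** Apply Proposition 11 with $\gamma=\varepsilon$ and output $\operatorname{sgn}p$. For every Boolean tree $h$ of depth at most $k$,
$$\langle f,\operatorname{sgn}p\rangle\ \ge\ \mathbb E|p|-\varepsilon\ \ge\ \langle p,h\rangle-\varepsilon\ \ge\ \langle f,h\rangle-2\varepsilon.\tag{7}$$
Hence $\operatorname{err}(\operatorname{sgn}p)\le\operatorname{err}(h)+\varepsilon$.

On the cube, $|\Omega_i|\le2$. For $k=1$ we have $1/\tau=O((n/\varepsilon)\log(2n/\varepsilon))$. Theorem 8 then gives $\tilde O(n^9/\varepsilon^8)$ queries. ∎

**Proof of Theorem 3.** Put $W'=2W+1$. Apply Proposition 11 with $k=1$ and $\gamma=\varepsilon/W'$, and output $\operatorname{sgn}p$.

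Let $g=\operatorname{sgn}(a_0+\sum a_ih_i)\in\mathcal C$ and set $H=1+2(a_0+\sum a_ih_i)$. Since the weights are integers, $gH\ge1$ everywhere. Also $|H|\le W'$, and (5) gives $|\langle f-p,H\rangle|\le W'\gamma=\varepsilon$.

Since $|p|\le1$, we have $g-p=g\,|g-p|$. Moreover $|g-p|\ge1$ wherever $\operatorname{sgn}p\ne g$. Therefore
$$\Pr[\operatorname{sgn}p\ne g]\le\mathbb E|g-p|\le\langle g-p,H\rangle\le\varepsilon+W'\,\mathbb E|g-f|=\varepsilon+2W'\operatorname{err}(g).$$
Adding $\operatorname{err}(g)$ and taking the infimum over $g$ gives the stated bound.

The intersection of $h_1,\dots,h_k$ is $\operatorname{sgn}(\sum_ih_i-k)$, which has $W=2k$. ∎

**Proof of Theorem 4.** Apply Proposition 11 with $k=1$ and $\gamma=(\varepsilon/(14W))^2$, where $\varepsilon<1$.

Let $g=\sigma(w\cdot x)$ with $\sigma$ monotone. For $t>0$, each of the sets $\{g>t\}$ and $\{g<-t\}$ is an open or closed halfspace, possibly empty or all of $\mathbb R^n$. Each has mass at most $\|g\|^2/t^2$. Now use
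$$g=\int_0^\infty\big(1\{g>t\}-1\{g<-t\}\big)\,dt.$$
By (5) and $|f-p|\le2$,
$$|\langle f-p,g\rangle|\le2\int_0^\infty\min\Big(\gamma,\frac{2\|g\|^2}{t^2}\Big)dt=4\sqrt{2\gamma}\,\|g\|\le6\sqrt\gamma\,\|g\|.$$
Thus $|\langle f-p,h\rangle|\le6W\sqrt\gamma$ for every $h$ in the theorem. It follows that
$$\mathbb E(Y-p)^2-\mathbb E(Y-h)^2=2\langle f-p,h-p\rangle-\|h-p\|^2\le12W\sqrt\gamma+2\gamma\le\varepsilon.\qquad∎$$

**Proof of Theorem 5.** Run Steps 2 and 3 of Section 6 with the letters as cells, $\gamma=\varepsilon$ and $\Lambda=2^{B/2}$.

Let $h\in\mathcal C$ and fix a cut. As usual, the transcript of a protocol determines its output. Fix the public coins so that the error under $\hat\mu$ is at most $\varepsilon^2/(64n)$. The resulting function $h_j$ satisfies $\|h-h_j\|_{\hat\mu}\le\varepsilon/(4\sqrt n)=\eta$. It is constant on each part of a partition into at most $2^B$ rectangles, and $\sum_Q\sqrt{\hat\mu(Q)}\le2^{B/2}$.

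So $h$ is $(\Lambda,\eta)$-separable. Inequality (6) holds for $h$, and (7) finishes the proof.

For an automaton or an ordered branching program, the first party sends the current state and the second announces the answer. This is an error-free protocol with $B=\lceil\log_2w\rceil+1$. ∎

## 8. Scope

We have not optimized the exponents. The hypotheses are improper, which is necessary for Theorem 1 in the Gaussian case under the small-set expansion hypothesis [DKK+24]. The main question of [GKK08b], agnostic learning of DNF, is not settled here. Theorem 3 loses a factor $O(W)$ in opt, and Theorem 2 is exponential in the number of terms.

## Appendix: exact rational arithmetic

**Diagonalization.** Let $M$ be a rational symmetric $d\times d$ matrix and let $\zeta=\tau^2/8$. We use Jacobi's method with rational rotations. While the off-diagonal part has Frobenius norm greater than $\zeta$, pick an off-diagonal entry with $|M_{ab}|>\zeta/d$.

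A rotation by $\theta$ in the $(a,b)$ plane changes this entry to
$$M'_{ab}=M_{ab}\cos2\theta+\tfrac12(M_{aa}-M_{bb})\sin2\theta.$$
This expression vanishes for some $|\theta|\le\pi/4$, and it is $O(\|M\|_F)$-Lipschitz in $\theta$. Consider the rotations
$$(\cos\theta,\sin\theta)=\Big(\frac{1-s^2}{1+s^2},\frac{2s}{1+s^2}\Big).$$
Searching a rational grid of $s\in[-1,1]$ of polynomial size finds one with $|M'_{ab}|\le\zeta/(2d)$.

The sum of squared off-diagonal entries then falls by $2(M_{ab}^2-M_{ab}'^2)\ge\zeta^2/d^2$. So at most $d^2\|M\|_F^2/\zeta^2$ rotations are needed, and $\|M\|_F=O(d)$ in our application. Their product $U$ is rational, exactly orthogonal, and of polynomial bit length. Take $D$ to be the diagonal of $U^\top MU$.

**Square probabilities.** The square roots of a probability vector form a unit vector $s$. Approximate $(s_2,s_3,\dots)/(1+s_1)$ by a rational vector $v$. Then
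$$\frac{(1-|v|^2,\ 2v)}{1+|v|^2}$$
is a rational unit vector. This map is Lipschitz and returns $s$ at the exact value. In Step 2 all entries of $s$ are at least $\sqrt\rho$. So $O(\log(q/\rho))$ bits per entry of $v$ preserve positivity and give the required accuracy.

**Bit growth.** Each core is computed only from a rounded matrix $M$ and from $\mu_j$. Its bit length is therefore bounded by a fixed polynomial, regardless of earlier steps. Each update multiplies a common denominator of $p(x)$ by a number of polynomial bit length. All sampling probabilities in Lemma 6 are rational and can be sampled exactly in expected polynomial time.

We abort if a sampling routine exceeds a suitable polynomial time limit, or if the bounds on $r_j$ or on the number of updates are violated. After a constant rescaling of $\delta$, this gives worst-case polynomial time.
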